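\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sg}{{\mathbb S}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Mbar}{{\overline{\mathcal M}}{}^n_0(\R)}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{hnote}{Historical Note}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{Analytic tessellations of moduli spaces and nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

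\begin{abstract}
We realize the tessellation of $\Mbar$ by associahedra as a tiling by congruent, convex, right-angled polytopes in a real-analytic Riemannian metric with nonpositive curvature operator. Up to any prescribed arity, the compositions of the mosaic operad are totally geodesic isometric embeddings. The only planes of zero curvature are those which these compositions force to be flat.
\end{abstract}

\maketitle

\baselineskip=15pt

\section{The Moduli Space}

\subsection{}
Let $M_n=\Mbar$ be the space of real points of the moduli space of stable genus zero curves with $n$ labeled points. It is a closed, connected, real algebraic manifold of dimension $n-3$ with an action of $\Sg_n$. We first recall the combinatorial structure that is to be made geometric.

\begin{defn}
A \emph{split} $e$ is a partition of the labels into two sets, each with at least two elements. The curves with a node inducing this partition form the \emph{wall} $D_e$. A \emph{stratum} is a nonempty intersection of walls, with $M_n$ itself included.
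\end{defn}

Joining two curves at marked points gives the compositions
\begin{equation}\label{e:comp}
M_a\times M_b\longrightarrow M_{a+b-2}
\end{equation}
of the \emph{mosaic operad}. Each composition identifies its source with a wall, so every stratum is a product of smaller moduli spaces. Following work of Kapranov~\cite{kap}, Devadoss showed that the walls cut $M_n$ into $\frac12(n-1)!$ copies of the associahedron $K_{n-1}$, glued by twisting polygons along diagonals~\cite[Theorem 3.1.3]{dev}. We call these copies \emph{tiles}. They are permuted transitively by $\Sg_n$. A count of cells gives $\chi(M_n)=(-1)^{(n-3)/2}(n-2)((n-4)!!)^2$ for odd $n$~\cite[Theorem 3.2.3]{dev}.

\begin{exmp}
The space $M_4$ is a circle, and $M_5$ is a surface which can be built from twelve right-angled hyperbolic pentagons. The space $M_6$ has ten walls $M_4\times M_4$. These tori are incompressible, so $M_6$ has no metric of negative curvature. The same obstruction is present for all $n\ge6$.
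\end{exmp}

\subsection{}
Suppose a stratum is totally geodesic and is a Riemannian product. Then the planes in the next definition necessarily have zero curvature.

\begin{defn}
A tangent $2$-plane of $M_n$ is a \emph{product plane} if it is tangent to some stratum, and its projection to each factor of that stratum has dimension at most one.
\end{defn}

\begin{thm}\label{t:main}
Fix $N\ge3$. The real algebraic manifolds $M_n$, $3\le n\le N$, carry real-analytic Riemannian metrics with the following properties.
\begin{enumerate}
\item The metric on $M_n$ is $\Sg_n$-invariant and has nonpositive curvature operator.
\item The walls are totally geodesic and meet at right angles. Thus the $\frac12(n-1)!$ tiles are congruent right-angled polytopes, and their lifts to the universal cover are convex.
\item The compositions \eqref{e:comp} are isometric embeddings of Riemannian products.
\item A plane has zero sectional curvature if and only if it is a product plane. All other planes have negative curvature.
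\end{enumerate}
\end{thm}

Since $N$ is arbitrary, the theorem applies to every $M_n$. Given (2) and (3), the set of flat planes in (4) is the smallest possible. The metrics do depend on $N$, and we do not know whether a single analytic family can serve for all arities at once.

\begin{hnote}
Davis, Januszkiewicz, and Scott~\cite{djs} proved that $M_n$ is aspherical by showing that the cubical complex dual to the tessellation is locally CAT(0). That metric is singular. A locally CAT(0) manifold need not carry any Riemannian metric of nonpositive curvature, even in dimension four~\cite{djl}. For $n=6$ the existence of a smooth metric belongs to three-manifold theory, \emph{cf}.\ \cite{leeb}; we know of no earlier published construction for $n\ge7$. The closest analytic examples are Schroeder's closed cusps~\cite{sch} and the metrics of Abresch and Schroeder~\cite{as} on blow-ups of hyperbolic manifolds along codimension two submanifolds.
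\end{hnote}

Our starting point is the Weil--Petersson metric on the open tiles. Gluing Weil--Petersson completions along their strata is an idea of Yamada~\cite{yam}. The curvature of the glued metric vanishes to high order at the walls, so a direct analytic approximation could destroy its sign. We therefore shorten the metric in the directions normal to the walls (\S\ref{s:curv}). This makes nonpositive curvature stable under perturbations which respect the operad, and we find analytic perturbations of that kind in \S\ref{s:approx}.

\section{The Polygons}

\subsection{}
Remove the marked points and nodes from a stable real curve. Each component then has a complete hyperbolic metric, and is the double of an ideal polygon.\footnote{Marked points are the vertices of these polygons. In the mosaics of \cite{dev} they are drawn as sides.} A \emph{diagonal} is the common perpendicular of two nonadjacent sides. It determines a split $e$, and it doubles to a closed geodesic whose length we call $\ell_e$. At a node we put $\ell_e=0$.

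Let $T$ be a planar trivalent tree with $n$ labeled leaves. By an \emph{edge} we always mean one of its $n-3$ internal edges, and we identify an edge with its split. An edge $e$ \emph{separates} two other edges if they lie on opposite sides of it.

Given real numbers $\rho=(\rho_e)_{e\in T}$, assign to each vertex of $T$ the right-angled hexagon whose alternate sides have lengths $|\rho_e|/2$. A side which corresponds to a leaf, or to $\rho_e=0$, becomes an ideal vertex. Glue neighboring hexagons according to the planar structure if $\rho_e>0$, and with a twist if $\rho_e<0$. Doubling gives a point of $M_n$ with $\ell_e=|\rho_e|$.

These are Fenchel--Nielsen coordinates with each twist angle equal to $0$ or $\pi$. They identify $\R^{n-3}$ with the union $U_T$ of the open cells whose closures contain the vertex $T$ of the tessellation. The identification is continuous by Lemma~\ref{l:family} below, and hence is a chart. For $e\in T$, the wall $D_e\cap U_T=\{\rho_e=0\}$ is the product of the charts of the two trees obtained by cutting $e$. The other walls miss $U_T$.

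\begin{nota}
In all local arguments we fix $p\in U_T$ and let $E$ be the set of edges with $\rho_e(p)=0$. We put $\la_e=\rho_e^2$ for $e\in E$ and $x_i=\rho_i$ for $i\notin E$. Each edge $i\notin E$ lies in a component $v$ of the curve $p$, and we write $i\in v$. Cutting a nearby curve along the geodesics of $E$ gives surfaces $Y_v$, which are doubles of polygons $P_v$. The polygon $P_v$ depends only on the list $b_v$ consisting of the $x_i$ with $i\in v$ and the $\la_e$ with $e$ incident to $v$.
\end{nota}

\begin{lem}\label{l:normals}
Consider the sides of $P_v$ along which it is doubled. Their unit normals in $\R^{2,1}$ can be chosen to be real-analytic functions of $b_v$, also across $\la_e=0$.
\end{lem}

\begin{proof}
Two sides joined by a perpendicular of length $\ell/2$ have normals with inner product $-\cosh(\ell/2)$. This is an entire function of $\ell^2$. The three normals of one hexagon have Gram determinant $1-a^2-b^2-c^2-2abc$ with $a,b,c\ge1$. This never vanishes, so the first hexagon can be placed analytically. Each further hexagon shares two normals with an earlier one. They span a nondegenerate plane, because the edge between the hexagons is not in $E$. The projection of the third normal to that plane is analytic, and so is its nonzero orthogonal component.
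\end{proof}

\begin{prop}\label{p:atlas}
The charts $U_T$ form a real-analytic atlas. Near a point of $D_e$, each change of charts has the form $(\rho_e,y)\mapsto(\pm\rho_e,F(\rho_e^2,y))$ with $F$ analytic.
\end{prop}

\begin{proof}
Any chart containing $p$ has $\pm\rho_e$, $e\in E$, among its coordinates. The sign is locally constant, since it only compares the orientations given to the two adjacent polygons. Up to sign, each remaining coordinate is twice the distance between two nonadjacent sides of some $P_v$. It is analytic in $b_v$ by Lemma~\ref{l:normals}.
\end{proof}

We write $L_n$ for the space $M_n$ with this analytic structure. The group $\Sg_n$ and the compositions act analytically on the spaces $L_n$. A diagonal not in $E$ has length bounded below near $p$. This follows from Lemma~\ref{l:normals} if it lies in some $P_v$, and from the collar theorem if it crosses a member of $E$.

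\subsection{}
Consider an end of $Y_v$ with boundary length $\ell$, where $\ell=0$ for a cusp. By the collar theorem~\cite[Chapter 4]{bus}, it has a conformal coordinate $\zeta=\theta+iy$, with $\theta\in\R/\Z$ and $\frac12<y\le\pi/2\ell$, in which the metric is
\[
\frac{\ell^2\,|d\zeta|^2}{\sin^2\ell y}.
\]
These regions are disjoint, and the fixed curves of the reflection are $\theta=0,\frac12$. Extending $w=e^{2\pi i\zeta}$ over a full disk at each end turns $Y_v$ into a sphere $\widehat Y_v$. Let $\Omega_v\subset Y_v$ be the complement of the regions $y>2$.

The whole collar of $e\in E$ is $\frac12<y<\pi/\ell_e-\frac12$. With a suitable choice of origins, its two coordinates satisfy
\[
w_ew_e'=\phi(\rho_e),\qquad\text{where}\quad \phi(\rho)=\sgn(\rho)\,e^{-2\pi^2/|\rho|}.
\]
The function $\phi$ is smooth and vanishes to infinite order at $0$.

\begin{lem}\label{l:family}
The spheres $\widehat Y_v$, with their coordinates $w$ on $\{y>1\}$, extend to holomorphic families over complex neighborhoods of $b_v(p)$. Plumbing by $w_ew_e'=t_e$ gives a holomorphic family of stable curves with parameters $(\la,x,t)$. The curve with coordinates $\rho$ is the fiber at $\la_e=\rho_e^2$, $t_e=\phi(\rho_e)$. The region $\Omega_v$ and its hyperbolic metric vary analytically with $b_v$.
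\end{lem}

\begin{proof}
Cover $\widehat Y_v$ by the disks $\{y>1\}$ and by small neighborhoods, in the upper half-plane, of the two polygons which make up $\Omega_v$. The transition maps between the last two sets are reflections in the sides of $P_v$, composed with one fixed reflection. They are analytic in $b_v$ by Lemma~\ref{l:normals}.

At an end, the map $\zeta\mapsto\frac2\ell\tanh\frac{\ell\zeta}2$ is an isometry from the strip $0<y<\pi/\ell$ to the upper half-plane. It is analytic in $\ell^2$ and is the identity at $\ell=0$. The transition map at this end is its composite with the isometry that carries the images of $\theta=0,\frac12$ to the corresponding sides of $P_v$. That isometry is analytic in $b_v$ as well. Indeed, $SO(2,1)$ acts freely on pairs of independent vectors, and its orbits are open in the fibers of the Gram map, which is a submersion.

All transition maps therefore extend holomorphically to complex $b_v$, and the cocycle identities persist. After shrinking the open sets slightly, they define the required families. The remaining assertions are immediate from the construction.
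\end{proof}

\subsection{}\label{ss:cross}
We compare these parameters with algebraic coordinates. To each edge $i$ of $T$ we attach a cross-ratio
\[
\tau_i=\frac{(z_1-z_3)(z_2-z_4)}{(z_1-z_4)(z_2-z_3)}
\]
of four suitably chosen marked points. Suppose $e\in E$ joins $v$ and $v'$. Then we take $z_1,z_3$ at or beyond two distinct special points of $v$ other than $e$, and choose $z_2,z_4$ in the same way for $v'$. For $i\in v$ we use points at or beyond four distinct special points of $v$, chosen so that these $\tau_i$ are local coordinates on the moduli space of $v$.

The $\tau_i$ are coordinates on $M_n$ near $p$, and $\tau_e$ is an equation for $D_e$. On the family of Lemma~\ref{l:family} they are holomorphic. The smoothing parameter of a node is unique up to a unit, so
\begin{equation}\label{e:unit}
\tau_e=t_eu_e,\qquad u_e\ne0\qquad(e\in E).
\end{equation}
The matrix $(\pa\tau_i/\pa x_j)_{i,j\notin E}$ is invertible at $p$, because the $x_j$ are Fenchel--Nielsen coordinates for the components.

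\begin{prop}\label{p:diffeo}
There are $\Sg_n$-equivariant diffeomorphisms $\Psi_n\colon L_n\to M_n$, $n\le N$, which commute with the compositions and preserve each cell.
\end{prop}

\begin{proof}
The function $\phi$ is convex on $[0,1]$. For $0<\delta\le1$, choose a smooth odd function $\phi_\delta$ which is convex on $[0,1]$, is linear with positive slope near $0$, and equals $\phi$ for $|\rho|\ge\delta$. Define $\Psi_n$ by cutting a curve along every diagonal geodesic with $\ell_e<\delta$, and plumbing it again with parameter $\phi_\delta(\rho_e)$. For small $\delta$ these geodesics are disjoint. The rule is equivariant, commutes with compositions, and maps each open cell into itself.

Near $p$, and for small $\delta$, the map $\Psi_n$ sends $\rho$ to the fiber at $\la_e=\rho_e^2$, $t_e=\phi_\delta(\rho_e)$. Hence it is smooth. By \eqref{e:unit},
\[
d\tau_e/\phi_\delta'(\rho_e)=u_e\,d\rho_e+O(|\rho_e|)
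\]
uniformly in $\delta$. Here we use $|\phi_\delta|\le|\rho|\,\phi_\delta'$ and $\phi_\delta'\le\phi'(1)$ on $[-1,1]$. The other rows of the Jacobian are bounded, and their $x$-block tends to an invertible matrix. So $\Psi_n$ is a local diffeomorphism on a neighborhood of $p$ that does not shrink as $\delta\to0$.

By compactness, $\Psi_n$ is a covering map for all $n\le N$ once $\delta$ is small. Interpolating between $\phi$ and $\phi_\delta$ gives a homotopy to the identity, so the covering has one sheet.
\end{proof}

\section{The Collars}

\subsection{}
On a smooth curve, the covector $\sum c_j\,dz_j$ is represented by the quadratic differential $q=\sum c_j\,dz^2/(z-z_j)$. Let $h\,|dz|^2$ be the hyperbolic metric. We normalize the Weil--Petersson metric $g$ by
\[
\langle q,q'\rangle=\frac2\pi\operatorname{Re}\int q\,\overline{q'}\,h^{-1},
\]
where the integral is against Lebesgue measure. This metric is $\Sg_n$-invariant. The open tiles are totally geodesic in the complex moduli space, because they are fixed by conjugation.

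In the collar of $e$, write
\[
q=\Big(\alpha^e_0(q)+\sum_{k\ge1}\big(\alpha_k\,w_e^k+\alpha_{-k}\,w_e'^{\,k}\big)\Big)\Big(\frac{dw_e}{w_e}\Big)^2 .
\]
For $q$ invariant under conjugation, Gardiner's formula \cite{gar}, \cite[\S3]{w2} reads, in our normalization,
\begin{equation}\label{e:gardiner}
\langle d\la_e,q\rangle=16\pi^2\alpha_0^e(q).
\end{equation}

Let $\omega_{ab}$ be the differential with residues $1$ and $-1$ at $z_a$ and $z_b$. Comparing residues shows that $d\log|\tau_i|$ is represented by $q_i=\omega_{12}\,\omega_{34}$. The $q_i$ are holomorphic on the entire family of Lemma~\ref{l:family}. On a nodal curve, $\omega_{ab}$ is supported on the chain of components between $z_a$ and $z_b$. This gives the following two facts.
\begin{itemize}
\item[(a)] If $t_e=0$ and $i\ne e$, then $q_i$ vanishes on the side of $e$ not containing $i$. Also $\tau_i$ depends only on the parameters of the side containing $i$.
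\item[(b)] The function $\alpha_0^e(q_i)-\delta_{ie}$ is divisible by $t_e$.
\end{itemize}

\begin{lem}\label{l:gram}
Near $p$,
\[
\langle q_i,q_j\rangle=S_{ij}(\la,x,t)+\sum_{e\in E}\frac{16\pi^4}{\ell_e^3}\,\alpha_0^e(q_i)\,\alpha_0^e(q_j),
\]
where $S_{ij}$ is smooth. At $t=0$, $S_{ij}$ is a sum over the components $v$. The $v$-th term depends only on $b_v$ and the restrictions of $q_i,q_j$ to $\widehat Y_v$. For $i,j\in v$, its value at $\la=0$ is the Weil--Petersson product on the component $v$.
\end{lem}

\begin{proof}
The integrals over the $\Omega_v$ are smooth in $(\la,x,t)$ by Lemma~\ref{l:family}. In a collar, let $\alpha_k$ and $\beta_k$ be the coefficients of $q_i$ and $q_j$. They are holomorphic in the parameters, real for real parameters, and $O(e^{3\pi|k|})$ by Cauchy's estimate on $y=\frac32$. The part $2\le y\le\pi/\ell-2$ of the collar contributes $32\pi^3\sum_k\alpha_k\beta_kJ_{|k|}$, where
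\[
J_k=\int_2^{\pi/\ell-2}e^{-4\pi ky}\,\frac{\sin^2\ell y}{\ell^2}\,dy .
\]
For $k\ge1$, let $H_k(a)$ be the integral of the same function over $[a,\infty)$. Since $\sin^2\ell y$ has period $\pi/\ell$,
\[
J_0=\frac{\pi}{2\ell^3}-2\int_0^2\frac{\sin^2\ell y}{\ell^2}\,dy,\qquad J_k=H_k(2)-t^{2k}H_k(-2).
\]
The functions $H_k(\pm2)$ are holomorphic in $\la=\ell^2$ for $|\la|<1$, and are $O(e^{\mp8\pi k})$. Apart from the term $\pi/2\ell^3$, the series therefore converges to a holomorphic function for small $t$. At $t=0$ it separates into one term for each side of the collar. A cusp contributes $32\pi^3\sum_{k\ge1}\alpha_k\beta_kH_k(2)$ with $\ell=0$. The lemma follows.
\end{proof}

\subsection{}
These formulas give the shape of $g$ along the walls.

\begin{defn}
A smooth function of $\rho$ near $p$ is \emph{even} if, for each $e\in E$, its Taylor series in $\rho_e$ along $\{\rho_e=0\}$ is even. We write $f\equiv_e0$ if this series vanishes.
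\end{defn}

Smooth functions of $(\la,x,t)$ are even. The operator $\pa/\pa\la_e=(2\rho_e)^{-1}\pa/\pa\rho_e$ preserves even functions, so an even function is smooth in $(\la,x)$ on each closed orthant. If $f$ is even and $f\equiv_e0$, then $f/|\rho_e|^k$ has the same two properties. Until \S\ref{ss:deform}, $\pa_e$ means $\pa/\pa\la_e$ for $e\in E$, and $\pa_i$ means $\pa/\pa x_i$ otherwise.

\begin{prop}\label{p:normal}
Near $p$,
\[
g=B+\sum_{e\in E}\frac{d\la_e^2}{16\,\la_e^{3/2}},
\]
where the coefficients $B_{ij}=B(\pa_i,\pa_j)$ are even. On the open stratum through $p$, the tensor $B$ restricts to the product of the Weil--Petersson metrics of the components. If $e\in E$ separates $i$ and $j$, then
\begin{equation}\label{e:P}
B_{ij}\equiv_e0\qquad\text{and}\qquad\pa_jB_{ik}\equiv_e0\quad\text{for every }k.
\end{equation}
\end{prop}

\begin{proof}
Let $Z_i=\grad\log|\tau_i|$. Then
\begin{equation}\label{e:Z}
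Z_i(\la_e)=16\pi^2\alpha_0^e(q_i)\quad(e\in E),\qquad Z_i(\log|\tau_j|)=\langle q_i,q_j\rangle\quad(j\notin E).
\end{equation}
These functions are even, by Lemma~\ref{l:gram} and (b). At $p$ they form a block triangular invertible matrix. The Jacobian of $(\la_e,\log|\tau_j|)$ with respect to $(\la,x)$ is also even and invertible. Hence the coframe $\eta^i$ dual to the $Z_i$ has even coefficients in $d\la$ and $dx$. By \eqref{e:Z} and (b), $\eta^e\equiv_ed\la_e/16\pi^2$. Now
\[
g=\sum_i\eta^i\otimes d\log|\tau_i|,\qquad d\log|\tau_e|=\pi^2\la_e^{-3/2}d\la_e+d\log|u_e|,
\]
and the first assertion follows.

At $t=0$, the matrix $(\langle q_i,q_j\rangle)_{i,j\notin E}$ has one block for each component $v$. That block and the $\tau_j$ with $j\in v$ depend only on $b_v$. Moreover, for $j\notin E$,
\[
d\log|\tau_j|=\sum_k\langle q_k,q_j\rangle\,\eta^k .
\]
On the stratum the $\eta^e$ restrict to zero, so Lemma~\ref{l:gram} gives the second assertion.

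By continuity, it suffices to prove \eqref{e:P} near points of $D_e$ lying on no other wall. We may thus assume $E=\{e\}$. This adds terms $d\la_f^2/16\la_f^{3/2}$ to $B$ and reparametrizes single coordinates, neither of which affects \eqref{e:P}.

Let $i\in v$, and evaluate the last display on $\pa_i$, working modulo $\equiv_e$. Since $\eta^e(\pa_i)\equiv_e0$, we find that $\eta^k(\pa_i)$ vanishes unless $k\in v$, and is then a function of $b_v$. Consequently
\[
B(\pa_i,\cdot)\equiv_e\sum_{k\in v}\eta^k(\pa_i)\,d\log|\tau_k|
\]
is a $1$-form in the variables $b_v$ alone. This is \eqref{e:P}.
\end{proof}

\begin{hnote}
The product behavior of $g$ at the boundary goes back to Masur~\cite{mas}, and the first correction term to Obitsu and Wolpert~\cite{ow}. Complete expansions, with logarithms allowed, are due to Mazzeo and Swoboda~\cite{ms} and to Melrose and Zhu~\cite{mz}. We have derived directly the particular form needed below.
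\end{hnote}

\section{The Curvature}\label{s:curv}

\subsection{}
Put $m_0(\la)=16\la^{3/2}$. Choose a smooth function $m_1$ on $[0,\infty)$ with positive derivative, equal to $16\la$ near $0$ and to $m_0$ for $\la\ge1$. For $0<\ep\le1$ let $m_\ep(\la)=\ep^{3/2}m_1(\la/\ep)$. Uniformly for $0\le\ep\le1$ and $0<\la\le1$, we have
\begin{equation}\label{e:m}
c\la^{3/2}\le m_\ep\le C\la,\qquad m_\ep/m_\ep'\le C\la .
\end{equation}
In an open orthant at $p$, consider the tensors
\begin{equation}\label{e:geps}
g^\ep=B+\sum_{e\in E}\frac{d\la_e^2}{m_\ep(\la_e)},
\end{equation}
so that $g^0=g$. Abbreviate $m_e=m_\ep(\la_e)$ and $m_e'=m_\ep'(\la_e)$. We use the frame $X_e=m_e^{1/2}\pa_e$ for $e\in E$ and $X_i=\pa_i$ for $i\notin E$. In this frame $g^\ep$ is positive definite near $p$, uniformly in $\ep$. For distinct edges $i,j$, define the weight
\[
\sigma_{ij}=\prod_{e\in E\cap\{i,j\}}(m_e')^{1/2}\prod_{\substack{e\in E\\ e\text{ separates }i,j}}m_e^{1/2}.
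\]
We regard the curvature tensor $R$ as a quadratic form on bivectors. Its sign is chosen so that its value on a unit decomposable bivector is the sectional curvature.

\begin{lem}\label{l:limit}
As the point tends to $p$ within the orthant, the numbers
\[
R(X_i,X_j,X_k,X_l)/\sigma_{ij}\sigma_{kl}
\]
computed from $g^\ep$ converge, uniformly in $\ep\in[0,1]$. Their limits $Q_{ijkl}$ do not depend on $\ep$.
\end{lem}

\begin{proof}
Treat the $m_e$ as independent variables. Let $\Delta$ be the diagonal matrix with entries $m_e$ on $E$ and $1$ elsewhere, and let $\Pi$ be the coordinate projection onto $E$. The inverse of $g^\ep$ in the coordinates $(\la,x)$ is
\[
H=(\Delta B+\Pi)^{-1}\Delta .
\]
It is smooth in $(\la,x,m)$ near $m=0$. It is symmetric, and its $e$-th row and column are divisible by $m_e$.

The Christoffel symbols of the first kind $\Gamma_{ij,r}$ are those of $B$, except that $\Gamma_{ee,e}$ has the extra term $-m_e'/2m_e^2$. In the coordinate frame,
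\begin{align*}
R_{ijkl}={}&\tfrac12\big(\pa_j\pa_kB_{il}+\pa_i\pa_lB_{jk}-\pa_i\pa_kB_{jl}-\pa_j\pa_lB_{ik}\big)\\
&+\sum_{r,s}H^{rs}\big(\Gamma_{jk,r}\Gamma_{il,s}-\Gamma_{ik,r}\Gamma_{jl,s}\big).
\end{align*}
Therefore
\[
R_{ijkl}=\sum_{S\subset E\cap\{i,j\}\cap\{k,l\}}F_S(\la,x,m)\prod_{e\in S}\frac{m_e'}{m_e},
\]
where the $F_S$ are smooth and independent of $\ep$.

Suppose $e\in E$ separates $i$ and $j$. We claim that $F_S\equiv_e0$ when $m_e=0$. The second derivatives in $R_{ijkl}$ are $\equiv_e0$ by \eqref{e:P}. Also by \eqref{e:P}, a symbol $\Gamma_{ik,r}$ is $\equiv_e0$ whenever $e$ separates $i$ and $r$, and likewise with $j$ in place of $i$. At $m_e=0$ the $e$-th row of $H$ vanishes, and $H^{rs}\equiv_e0$ whenever $e$ separates $r$ and $s$. Every quadratic term therefore contains a vanishing factor, which proves the claim. The same argument applies if $e$ separates $k$ and $l$.

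Apply Taylor's formula successively for the edges $e\in E$ that separate one of the two pairs. It writes $F_S$ as a sum of smooth multiples of monomials, each containing either $m_e$ or $\la_e^2$ for every such $e$.

Now pass to the frame $X_i$ and divide by $\sigma_{ij}\sigma_{kl}$. Each resulting term is a smooth function of $(\la,x,m)$ times a monomial, possibly $1$, in the quantities
\[
m_e^{1/2},\qquad(m_e/m_e')^{1/2},\qquad\la_e^2/m_e .
\]
By \eqref{e:m}, these tend to zero uniformly in $\ep$.
\end{proof}

\subsection{}
We can now determine the sign of $Q$ from the Weil--Petersson metric alone. Let $G(z,w)>0$ be the integral kernel of $(2-\Delta_h)^{-1}$ on the hyperbolic surface, where $\Delta_h\le0$ is the Laplacian. The next computation is that of Wu~\cite{wu}, specialized to real bivectors.

\begin{lem}\label{l:wu}
Let $Z_i$ be tangent vectors to an open tile, with harmonic Beltrami differentials $\mu_i$, and let $(a^{ij})$ be a real antisymmetric matrix. Put
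\[
A=\sum_{i<j}a^{ij}Z_i\wedge Z_j,\qquad F(z,w)=\sum_{i,j}a^{ij}\mu_i(z)\overline{\mu_j(w)} .
\]
Then the curvature of $g$ satisfies $-R(A,A)\ge\kappa\iint G\,|F|^2$, for a constant $\kappa>0$.
\end{lem}

\begin{proof}
The formula of Tromba and Wolpert \cite{tro,w1} (see \cite{w2} for punctured surfaces) states that $R(A,A)=\sum a^{ij}a^{kl}R_{i\bar\jmath k\bar l}$, where
\[
R_{i\bar\jmath k\bar l}=\kappa\iint G(z,w)\big[(\mu_i\bar\mu_j)(z)\,(\mu_k\bar\mu_l)(w)+(\mu_i\bar\mu_l)(z)\,(\mu_k\bar\mu_j)(w)\big].
\]
Thus
\[
R(A,A)=\kappa\iint G(z,w)\,[F(z,z)F(w,w)+F(z,w)F(w,z)].
\]
Antisymmetry gives $F(w,z)=-\overline{F(z,w)}$, so the second term contributes $-\kappa\iint G|F|^2$. It also shows that $F(z,z)$ is imaginary. The first term is therefore nonpositive, because $(2-\Delta_h)^{-1}$ is a positive operator.
\end{proof}

For the rest of this subsection take $\ep=0$, and approach $p$ with $x$ fixed and $\ell_e=\ell$ for all $e\in E$. Then $m_e=16\ell^3$ and $m_e'=24\ell$.

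The \emph{place} of an edge $i$ is $i$ itself if $i\in E$, and is the component containing $i$ otherwise. The weight $\sigma_{ij}$ depends only on the two places. For $e\in E$, let $\Omega_e$ be the part $\pi/4\le\ell y\le3\pi/4$ of its collar. For $i\in v$, put $\Omega_i=\Omega_v$.

Lower bounds for $G$ were used by Wolpert~\cite{w3} to bound sectional curvatures away from zero. We need one that matches our weights exactly.

\begin{lem}\label{l:green}
For $i\ne j$ and small $\ell$, we have $G\ge c\,\sigma_{ij}^2$ on $\Omega_i\times\Omega_j$.
\end{lem}

\begin{proof}
The kernel $G$ dominates the corresponding kernel of the hyperbolic plane, and $\Omega_v$ has bounded diameter. Hence $G\ge c$ on $\Omega_v\times\Omega_v$.

Let $\psi=G(z,\cdot)$, which is a positive supersolution of $2-\Delta_h$. Suppose that $\psi\ge\delta$ on $\Omega_v$, and that $e$ joins $v$ to $v'$. Measure $y$ from the side of $v'$, and put $s=\ell y$. On functions of $s$ we have $\Delta_h=\sin^2s\,\pa_s^2$. The function
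\[
f(s)=1-(s+\tan\ell-\ell)\cot s
\]
solves $\Delta_hf=2f$ and vanishes at $s=\ell$. It satisfies
\[
f(2\ell)\sim\tfrac76\ell^2,\qquad f\ge c\ \text{ on }[\tfrac\pi4,\tfrac{3\pi}4],\qquad f(\pi-2\ell)\sim\frac{\pi}{2\ell}.
\]
By the maximum principle, $\psi\ge\delta f/f(\pi-2\ell)$ for $\ell\le s\le\pi-2\ell$. Thus $\psi\ge c\delta\ell$ on $\Omega_e$, and $\psi\ge c\delta\ell^3$ on the circle $y=2$. If $z$ is at distance at least $1$ from $\Omega_{v'}$, Harnack's inequality extends the latter bound to all of $\Omega_{v'}$.

If $z\in\Omega_v$, iterate this along the path to the second place. If $z\in\Omega_e$, the case just proved and the symmetry of $G$ give $\psi\ge c\ell$ on the two neighboring regions $\Omega_v$, and we iterate from there. Each collar crossed costs a factor $\ell^3$, and each collar containing $z$ or $w$ costs a factor $\ell$. The product of these factors is comparable to $\sigma_{ij}^2$.
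\end{proof}

\begin{prop}\label{p:Q}
The quadratic form $Q$ is negative definite.
\end{prop}

\begin{proof}
Let $Z_i=\grad\log|\tau_i|$, now multiplied by $\ell^{3/2}$ when $i\in E$. Its harmonic Beltrami differential $\mu_i$ is a constant multiple of $\bar q_i/h$, with the same extra factor. We use \eqref{e:Z}, the facts (a) and (b), and the expansion of $q_i$ in the collars. Up to errors that are $O(\ell^k)$ for every $k$, they give the following.
\begin{enumerate}
\item[(i)] The $Z_i$ of a given place are combinations of the $X_k$ of that place, by a matrix with an invertible limit. The only further term is in $Z_e$, $e\in E$. It is a combination, with coefficients $O(\ell^{3/2})$, of the $X_k$ of the two components meeting at $e$.
\item[(ii)] The Gram matrix of the $\mu_i$ of a given place, taken over the region of that place, has a positive definite limit. On all other regions the $\mu_i$ vanish, except that $\mu_e$ has $L^2$-norm $O(\ell^{3/2})$ on the two neighboring regions $\Omega_v$.
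\end{enumerate}
For a component, the positivity in (ii) holds because independent holomorphic differentials remain independent on an open set.

Moving one place from $e$ to a neighboring component multiplies $\sigma$ by $O(\ell^{-1/2})$, and every $\sigma_{ij}$ is comparable to a power of $\ell$. Hence all the error terms above are negligible relative to the weights.

Let $a\ne0$ be antisymmetric, and put
\[
A=\sum_{i<j}\sigma_{ij}^{-1}a^{ij}Z_i\wedge Z_j=\sum_{k<l}A^{kl}X_k\wedge X_l .
\]
By (i), the numbers $\sigma_{kl}A^{kl}$ converge to $\hat a^{kl}$, where $a\mapsto\hat a$ is a linear isomorphism. So $R(A,A)\to Q(\hat a,\hat a)$.

Choose $i,j$ with $a^{ij}\ne0$, and let $F$ be the kernel attached to $A$ in Lemma~\ref{l:wu}. By (ii), the quantity $\sigma_{ij}^2\iint_{\Omega_i\times\Omega_j}|F|^2$ has a positive limit. Lemmas~\ref{l:wu} and~\ref{l:green} now give $Q(\hat a,\hat a)<0$.
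\end{proof}

\subsection{}\label{ss:deform}
We return to the coordinates $\rho$, and from here on $\pa_i=\pa/\pa\rho_i$. For an edge $e$ of $T$, let $I_e$ be the module of symmetric $2$-tensors $k$ on $U_T$ with the following property: $k_{ij}$ is divisible by $\rho_e$ when exactly one of $i,j$ equals $e$, and by $\rho_e^2$ otherwise.

\begin{defn}
Fix $c>0$. A family of smooth $\Sg_n$-invariant metrics $g_n$ on $L_n$, $n\le N$, is \emph{mosaic} if, in every chart $U_T$ and for every $e\in T$,
\begin{equation}\label{e:mosaic}
g_n\equiv c\,d\rho_e^2+g^{T_1}+g^{T_2}\pmod{I_e}.
\end{equation}
Here $T_1,T_2$ are the trees obtained by cutting $e$. For a tree $A$ with $a$ leaves, $g^A$ denotes $g_a$ written in the chart $U_A$.
\end{defn}

By Proposition~\ref{p:atlas}, neither $I_e$ nor the class of the right side of \eqref{e:mosaic} depends on the chart. Condition \eqref{e:mosaic} implies that the walls are totally geodesic and mutually orthogonal, and that the compositions are isometric. Put
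\[
W_{ij}=\prod_{e\text{ separates }i,j}\rho_e ,
\]
where the product is now over all edges of $T$.

\begin{lem}\label{l:div}
For a mosaic family, $R_{ijkl}=W_{ij}W_{kl}\widehat R_{ijkl}$ with $\widehat R$ smooth. The matrix $\widehat R$ depends continuously on the family in the $C^\infty$ topology.
\end{lem}

\begin{proof}
Suppose $e$ separates $k$ and $l$. Along $D_e$, the vectors $\pa_k$ and $\pa_l$ are tangent to different factors of a totally geodesic product. The Gauss and Codazzi equations give $R(\cdot,\cdot,\pa_k,\pa_l)=0$ on $D_e$. The two factor distributions are parallel along $D_e$, so also $(\nabla_XR)(\cdot,\cdot,\pa_k,\pa_l)=0$ there for $X$ tangent to $D_e$.

Suppose that $e$ separates $i$ and $j$ as well. On $D_e$ we then have
\[
\pa_eR_{ijkl}=(\nabla_{\pa_e}R)(\pa_i,\pa_j,\pa_k,\pa_l),
\]
because each connection term retains one separated pair. This vanishes by the second Bianchi identity and the previous paragraph. Taylor's formula with integral remainder, applied in each variable in turn, gives both assertions.
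\end{proof}

\begin{defn}
A mosaic family is \emph{nondegenerate} if each point lies in a chart in which $\widehat R$ is negative definite at that point.
\end{defn}

By Lemma~\ref{l:div} and compactness, nondegeneracy is an open condition among mosaic families.

\begin{thm}\label{t:smooth}
For all sufficiently small $\ep>0$, the tensors
\[
g^\ep=g+\sum_e\Big(\frac1{m_\ep(\ell_e^2)}-\frac1{m_0(\ell_e^2)}\Big)\big(d(\ell_e^2)\big)^2,
\]
summed over the diagonals of each tile, extend to a nondegenerate mosaic family on $L_3,\dots,L_N$.
\end{thm}

\begin{proof}
By Lemma~\ref{l:limit} and Proposition~\ref{p:Q}, each point $p$ has a neighborhood on whose open orthants the metrics \eqref{e:geps} satisfy
\begin{equation}\label{e:bound}
-R(A,A)\ge c'\sum_{i<j}\sigma_{ij}^2(A^{ij})^2\qquad\text{for }A=\sum_{i<j}A^{ij}X_i\wedge X_j .
\end{equation}
The neighborhood and the constant $c'>0$ do not depend on $\ep\in[0,1]$. Shrink the neighborhood so that the diagonals outside $E$ have lengths bounded below on it. Cover $L_3,\dots,L_N$ by finitely many such neighborhoods, and take $\ep$ smaller than the squares of all these lower bounds. On each neighborhood, the tensor in the theorem is then given by \eqref{e:geps}.

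Near $\rho_e=0$ we have $d\la_e^2/m_\ep(\la_e)=d\rho_e^2/(4\sqrt\ep)$. Since $B$ has even coefficients and $d\la_e=2\rho_e\,d\rho_e$, the tensor $g^\ep$ is a smooth metric on $L_n$. It is clearly invariant.

The restriction of $g^\ep$ to $D_e$ is the product of the metrics $g^\ep$ of the two factors. This holds on the open stratum by Proposition~\ref{p:normal}, and everywhere by continuity. Evenness now gives \eqref{e:mosaic} with $c=1/(4\sqrt\ep)$.

Finally, fix $\ep$. Up to bounded factors with bounded inverses, $X_i$ equals $\pa/\pa\rho_i$, $m_e'$ equals $1$, and $m_e^{1/2}$ equals $|\rho_e|$. Hence $\sigma_{ij}$ is comparable to $|W_{ij}|$. So \eqref{e:bound} says that $\widehat R$ is uniformly negative definite off the walls, and by continuity it is so on the walls too.
\end{proof}

\section{The Approximation}\label{s:approx}

\subsection{}
We use three results of Cartan and Grauert \cite{car,gra} about a compact real-analytic manifold. It embeds analytically in a Euclidean space. The first cohomology of the sheaf of analytic sections of an analytic vector bundle on it vanishes. The analytic sections of such a bundle are $C^\infty$-dense in the smooth ones.

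\begin{prop}\label{p:dense}
Every mosaic family is a $C^\infty$ limit of real-analytic mosaic families.
\end{prop}

\begin{proof}
We induct on $n$, starting from the point $L_3$. Suppose that analytic metrics $g_a'$, $a<n$, satisfy \eqref{e:mosaic} and run through a sequence converging to the $g_a$.

In a chart $U_T$, let $\pi_e$ truncate the Taylor expansion in $\rho_e$ of each coefficient of a tensor, so that $\ker\pi_e=I_e$. For a nonempty set $S$ of edges, put
\[
b_S=\sum_{e\in S}c\,d\rho_e^2+\sum_Ag'^{A},
\]
where $A$ runs over the trees obtained by cutting $T$ along $S$. The inductive hypothesis gives $\pi_eb_S=b_{S\cup\{e\}}$. Therefore the analytic tensor
\[
\beta_T'=\sum_{S\ne\emptyset}(-1)^{|S|-1}b_S
\]
satisfies $\pi_e\beta_T'=b_{\{e\}}$ for every $e$. In other words, $\beta_T'$ solves \eqref{e:mosaic} on $U_T$. Define $\beta_T$ in the same way from the $g_a$.

Let $\mathcal I$ be the intersection of the $I_e$ over all walls. In a chart it consists of the tensors whose coefficients are divisible by prescribed monomials. It is thus the sheaf of sections of an analytic vector bundle. The differences $\beta_T'-\beta_{T'}'$ form an analytic cocycle in $\mathcal I$. Hence there is a global analytic tensor $s_0$ with $s_0-\beta_T'\in\mathcal I$ on each $U_T$.

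Fix a partition of unity $\chi_T$ subordinate to the charts, and put
\[
s=g_n+\sum_T\chi_T\,(\beta_T'-\beta_T).
\]
Then $s\to g_n$ along the sequence. Since $g_n-\beta_T\in\mathcal I$ on $U_T$, the difference $s-s_0$ is a smooth section of $\mathcal I$. Approximate it by an analytic section of $\mathcal I$, add $s_0$, and average over $\Sg_n$. Each of these steps preserves \eqref{e:mosaic}. We obtain analytic tensors $g_n'$ converging to $g_n$, and they are eventually positive definite.
\end{proof}

\begin{prop}\label{p:analytic}
The diffeomorphisms of Proposition~\ref{p:diffeo} can be chosen real-analytic.
\end{prop}

\begin{proof}
Embed $M_n$ analytically and equivariantly in an orthogonal representation $V$ of $\Sg_n$, for instance by taking all translates of one analytic embedding. We repeat the preceding induction for $V$-valued functions on $L_n$.

Now $\pi_e$ sets $\rho_e=0$. The function $b_S$ is obtained by applying the analytic maps $\Psi_a'$, $a<n$, to the factors and then composing in the operad. Associativity gives $\pi_eb_S=b_{S\cup\{e\}}$. The sheaf $\mathcal I$ consists of the $V$-valued functions vanishing on all walls.

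We obtain equivariant analytic maps $L_n\to V$ which converge to $\Psi_n$ and take the prescribed values on the walls. Compose them with the nearest point projection to $M_n$. This projection is analytic and equivariant near $M_n$, and it does not alter the values on the walls. The resulting maps $\Psi_n'$ are eventually diffeomorphisms. They preserve each wall and are close to $\Psi_n$, so they preserve each cell.
\end{proof}

\subsection{}
The pieces can now be assembled.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Theorem~\ref{t:smooth}, Proposition~\ref{p:dense}, and the openness of nondegeneracy provide a nondegenerate analytic mosaic family on $L_3,\dots,L_N$. Transport it to $M_3,\dots,M_N$ by Proposition~\ref{p:analytic}.

For a bivector $A=\sum_{i<j}A^{ij}\pa_i\wedge\pa_j$, the number $R(A,A)$ is the value of the negative definite form $\widehat R$ on $(W_{ij}A^{ij})$. This proves (1). Statements (2) and (3) follow from \eqref{e:mosaic}. The lifted tiles are convex because they are cut out of a Hadamard manifold by totally geodesic hypersurfaces.

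Product planes are flat by (2) and (3). Conversely, let $\Sigma$ be a plane of zero curvature at $p$. Then $d\rho_i\wedge d\rho_j$ vanishes on $\Sigma$ whenever no edge of $E$ separates $i$ and $j$. Let $E'$ be the set of $e\in E$ for which $d\rho_e$ vanishes on $\Sigma$. The plane $\Sigma$ is tangent to the stratum $\bigcap_{e\in E'}D_e$.

Let $i,j$ be edges in the same factor of this stratum, and let $e_1,\dots,e_s$ be the edges of $E$ separating them, in order. None of these belongs to $E'$. Restrict the forms
\[
d\rho_i,\ d\rho_{e_1},\ \dots,\ d\rho_{e_s},\ d\rho_j
\]
to $\Sigma$. Consecutive ones are linearly dependent, and the inner ones are nonzero. Hence $d\rho_i\wedge d\rho_j$ vanishes on $\Sigma$. So $\Sigma$ projects to at most a line in each factor, which proves (4).
\end{proof}

\subsection{}
The Cartan--Hadamard theorem recovers the asphericity of $M_n$ from Theorem~\ref{t:main}. We end with some further consequences. The last of them is a pointwise version of the sign in Devadoss's formula for $\chi(M_n)$.

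\begin{cor}
Let $n\ge5$, and give $M_n$ the metric constructed above.
\begin{enumerate}
\item The Ricci curvature is negative everywhere.
\item The simplicial volume of $M_n$ is positive.
\item If $n$ is odd, the Gauss--Bonnet integrand vanishes nowhere and has sign $(-1)^{(n-3)/2}$.
\end{enumerate}
\end{cor}

\begin{proof}
If the edges $i,j$ share a vertex, then $W_{ij}=1$. Given a tangent vector $X\ne0$, choose $i$ with $d\rho_i(X)\ne0$ and an edge $j$ adjacent to $i$. There is a vector $Y$ with $(X\wedge Y)^{ij}\ne0$. The plane spanned by $X$ and $Y$ has negative curvature, which gives (1).

Connell and Wang~\cite{cw} proved that a closed nonpositively curved manifold has positive simplicial volume if all sectional curvatures are negative at one point. Any interior point of a tile will do, which gives (2).

For (3), let $n-3=2k$, and write $R=-\sum_s\omega_s\otimes\omega_s$ at a point, where the $\omega_s$ are $2$-forms. The Gauss--Bonnet integrand is a positive multiple of
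\[
(-1)^k\sum_{s_1,\dots,s_k}|\omega_{s_1}\wedge\dots\wedge\omega_{s_k}|^2 .
\]
By nondegeneracy, the span of the $\omega_s$ contains $d\rho_i\wedge d\rho_j$ for all adjacent $i,j$. The $2k$ edges of $T$ form a tree, and so can be partitioned into adjacent pairs. Some term of the sum is therefore nonzero.
\end{proof}

\end{document}
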